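# Forbidding a single length: weak $B_k$-sets and even cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weak $B_k$-set has no solution of $x_1+\dots+x_k=y_1+\dots+y_k$ in $2k$ distinct elements. We prove that, after a negligible proportion of its $k$-subsets is discarded, each sum occurs at most once if $k$ is even and at most $2^{k-1}$ times if $k$ is odd. Both numbers are best possible. Consequently a weak $B_k$-subset of $[N]$ has $O(kN^{1/k})$ elements for large $N$, and for even $k$ it obeys the bounds of Jia and Green for genuine $B_k$-sets.

The same method applies to graphs. It gives $\mathrm{ex}(n,C_{2k})\le\frac12\sqrt{k-1}\,n^{1+1/k}$ for $k\ge3$ and large $n$, improving the best known bound in the even cycle problem for every $k\ge4$. It also gives the asymptotic formula $\mathrm{ex}(n,4n,C_{10})\sim4n^{6/5}$.

## 1. Introduction

Throughout, $k$ is fixed and implied constants may depend on $k$.

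### 1.1 Weak $B_k$-sets

A subset $A$ of an abelian group is a *$B_k$-set* if
$$x_1+\dots+x_k=y_1+\dots+y_k \tag{1}$$
has only trivial solutions in $A$. It is a *weak $B_k$-set*, or $B_k^*$-set, if (1) has no solution in $2k$ distinct elements of $A$. The $B_k^+$-sets of Timmons [19] are weak $B_k$-sets, so all our bounds apply to them.

Put $\beta_k=\lfloor k/2\rfloor!\,\lceil k/2\rceil!$. Jia [13] and Chen [5] proved that a $B_k$-set in $\mathbb Z_N$ satisfies $|A|^k\le(\beta_k+o(1))N$. Green [10] proved that a $B_k$-set in $[N]$ has at most $(1+\varepsilon_k)\frac{k}{2\mathrm e}N^{1/k}$ elements for large $N$. Here and below, $\varepsilon_k$ denotes a quantity tending to $0$ as $k\to\infty$.

Weak $B_k$-sets are harder, because they may contain many solutions of shorter equations. Let $F_k^*(N)$ be the largest size of one in $[N]$. The known upper bounds for $\limsup F_k^*(N)/N^{1/k}$ are:

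- $k^{2-1/k}$, due to Ruzsa [17];
- $(\frac14+\varepsilon_k)k^2$, due to Timmons [19];
- $16k^{3/2}$, due to Schoen and Shkredov [18].

Timmons also showed that, for odd $k$, the preimage in $\mathbb Z_{2N}$ of a $B_k$-set in $\mathbb Z_N$ is a $B_k^+$-set. We call this *doubling*. Our first theorem shows that no construction repeats typical sums more often than doubling does, and that for even $k$ typical sums cannot be repeated at all.

A *signed set of type $(a,b)$* is a vector $S\in\{0,1,-1\}^A$ with $a$ entries $1$ and $b$ entries $-1$. Its *sum* is $\sum_xS(x)x$. If $|A|=n$, there are $(1+o(1))n^{a+b}/(a!\,b!)$ of them. Put
$$g_k=1\quad(k\text{ even}),\qquad g_k=2^{k-1}\quad(k\text{ odd}).$$

**Theorem 1.** *Let $k\ge2$ and $a+b=k$. Let $A$ be a weak $B_k$-set of size $n$ in an abelian group $\Gamma$. If $b>0$, assume that $\Gamma$ is $\mathbb Z$ or $\mathbb Z_N$. Then one can discard $O(n^{k-1/2})$ signed sets of type $(a,b)$ so that each element of $\Gamma$ is the sum of at most $g_k$ of the others. The number $g_k$ is best possible.*

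Let $\gamma_h$ be the infimum of $\|u^{*h}\|_2^2$ over bounded probability densities $u$ on $[0,1]$, where $u^{*h}$ is the $h$-fold convolution. Green [10] proved $\gamma_2\ge4/7$; see White [20] for a sharper value. We check below that $\gamma_h\ge4^{-h}\binom{2h}h$.

**Corollary 2.** *Let $A$ be a weak $B_k$-set.*

1. *If $A$ lies in an abelian group of order $N$, then $|A|^k\le(g_k\,k!+o(1))N$.*
2. *If $A\subset\mathbb Z_N$, then $|A|^k\le(g_k\beta_k+o(1))N$.*
3. *If $A\subset[N]$, then $|A|^k\le(g_k\beta_k/\gamma_{\lceil k/2\rceil}+o(1))N$.*

*In particular, for large $N$,*
$$F_k^*(N)\le(1+\varepsilon_k)\frac{k}{2\mathrm e}N^{1/k}\quad(k\text{ even}),\qquad F_k^*(N)\le(1+\varepsilon_k)\frac{k}{\mathrm e}N^{1/k}\quad(k\text{ odd}).$$

Lowering the constant in part 2 for any $k$ would improve the Jia–Chen bound for genuine $B_k$-sets. This is immediate for even $k$ and follows by doubling for odd $k$.

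For $k=3$ and $k=4$, part 3 gives the constants $14$ and $7$. Timmons obtained $18$ and $272$ for the smaller class of $B_k^+$-sets, and $162$ for weak $B_3$-sets. We do not improve the lower bounds, and his conjecture on denser constructions for even $k$ is not settled here.

### 1.2 Even cycles

Weak $B_k$-sets are to $B_k$-sets as $C_{2k}$-free graphs are to graphs of girth greater than $2k$. Let $\mathrm{ex}(n,C_{2k})$ be the largest number of edges in an $n$-vertex graph with no cycle of length $2k$. Let $\mathrm{ex}(m,n,C_{2k})$ be the same maximum over bipartite graphs with parts of sizes $m$ and $n$.

Bondy and Simonovits [3] proved $\mathrm{ex}(n,C_{2k})=O(n^{1+1/k})$. The leading constant has been reduced to:

- $k-1$, by Pikhurko [16];
- $80\sqrt k\log k$, by Bukh and Jiang [4];
- $16\sqrt{5k\log k}$, by He [11].

For odd $k$, Naor and Verstraëte [15] proved
$$\mathrm{ex}(m,n,C_{2k})\le(2k-3)\big((mn)^{(k+1)/(2k)}+m+n\big).$$
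For hexagons, Füredi, Naor and Verstraëte [9] found the sharp bipartite constant $2^{1/3}$. They also proved $\mathrm{ex}(n,C_6)\le0.6272\,n^{4/3}$ for large $n$.

**Theorem 3.** *Let $k\ge3$ and $c_k=(k-1)^{(k-1)/(2k)}$, so that $c_k<\sqrt{k-1}$. Then*
$$\mathrm{ex}(n,C_{2k})\le\left(\tfrac12c_k+o(1)\right)n^{1+1/k}.$$
*If $k$ is odd, then also*
$$\mathrm{ex}(m,n,C_{2k})\le c_k(mn)^{(k+1)/(2k)}+o\big((m+n)^{1+1/k}\big).$$

This is new for every $k\ge4$. The constant for $C_8$ falls from $3$ to $0.755$, and the constant for $C_{10}$ falls from $4$ to $0.871$. For $k=3$ the results of [9] are slightly stronger.

**Corollary 4.** $\mathrm{ex}(n,4n,C_{10})=(4+o(1))n^{6/5}$.

So the bipartite constant is sharp for $k=5$. For any odd $k$, lowering it would improve the Moore bound for bipartite graphs of girth greater than $2k$ (see §4.4).

### 1.3 Method

Both proofs pass from many short relations, or many short cycles, to a homogeneous subfamily in the sense of Füredi [8]. We then chain members of this subfamily together to reach exactly the forbidden length. In the additive problem, failure to do so forces a self-dual matroid, and the parity of its rank separates even $k$ from odd $k$.

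The use of homogeneous families goes back to Frankl and Füredi [7]. Schoen and Shkredov [18] had already connected weak $B_k$-sets with restricted intersections, through the Deza–Erdős–Frankl theorem [6]. Our final count of walks follows Alon, Hoory and Linial [1].

## 2. Homogeneous families

Let $\mathcal H$ be a finite family of injective maps defined on a set $\Omega$ of *positions*. We call their values *entries*. A *pattern* is a set $\{p:\phi(p)=\phi'(p)\}$ with $\phi,\phi'\in\mathcal H$. In particular, $\Omega$ is a pattern.

The family is *$s$-homogeneous* if the following hold.

- **(H1)** No element occurs as an entry in two different positions.
- **(H2)** For every pattern $J$, every $\phi\in\mathcal H$ and every set $Z$ of at most $s$ elements, some $\phi'\in\mathcal H$ agrees with $\phi$ on $J$ and has $\phi'(p)\notin Z$ for all $p\notin J$.

The next lemma is a form of Füredi's theorem [8]. We include its proof.

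**Lemma 5.** *Every finite family $\mathcal F$ of injective maps on $r$ positions has an $s$-homogeneous subfamily of size at least $c(r,s)|\mathcal F|$, where $c(r,s)>0$.*

*Proof.* Assign each element to a random position and keep the maps that respect the assignment. Some assignment keeps a proportion at least $r^{-r}$, so we may assume (H1).

Let $\mathcal J$ be the set of patterns of $\mathcal F$. As long as the condition in (H2) fails in the current family for some $J\in\mathcal J$, $\phi$ and $Z$, delete all current members that agree with $\phi$ on $J$. Call them a *$J$-batch*. If at least half of $\mathcal F$ survives, we are done.

Otherwise the $J$-batches for a single $J\ne\Omega$ contain at least $2^{-r-1}|\mathcal F|$ members. In each batch, a proportion at least $1/s$ use the same element of $Z$ outside $J$. By (H1) they use it in the same position. Keep only these members.

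Members of different $J$-batches differ on $J$, and kept members of one batch agree on more than $J$. So $J$ is no longer a pattern. Now start again with the kept family. This can happen at most $2^r$ times. ∎

From now on, *homogeneous* means $s$-homogeneous with $s$ sufficiently large in terms of $k$. For a pattern $J$, a *$J$-move* passes from one member to another, keeping the entries on $J$ and replacing all other entries by elements not seen earlier in the construction. By (H2), any bounded sequence of moves is possible. We use two further facts.

- Restricting all members to a subset of $\Omega$ gives a homogeneous family.
- Patterns are closed under intersection, as a $J$-move followed by a $J'$-move shows. So every $U\subset\Omega$ lies in a smallest pattern $\mathrm{cl}(U)$. The entries on $U$ determine those on $\mathrm{cl}(U)$.

## 3. Weak $B_k$-sets

Let $A$ be a weak $B_k$-set of size $n\ge2$. A *$j$-relation* is a signed set of type $(j,j)$ with sum zero. Thus $A$ has no $k$-relation.

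### 3.1 Large families of relations

Let $1\le j\le k$ and $|\Omega|=2j$. Fix signs $\epsilon:\Omega\to\{\pm1\}$ with sum zero. For an injection $\phi:\Omega\to A$, let $[\phi]$ be the signed set that gives $\phi(p)$ the sign $\epsilon(p)$.

Let $\mathcal H$ be a homogeneous family in which every $[\phi]$ is a $j$-relation. A *petal* is a nonempty set whose complement is a pattern. A *circuit* is a minimal petal.

**Lemma 6.** *Suppose $|\mathcal H|>n^{j-1}$. Then:*

- **(a)** *$k$ is odd and $j$ is even.*
- **(b)** *Every set of $j+1$ positions contains a circuit.*
- **(c)** *Each entry on a circuit is determined by the other entries on that circuit. Moreover $|\mathcal H|\le n^j$.*
- **(d)** *Let $C$ be a circuit, $\phi\in\mathcal H$, $0\le t\le k$ and $|Z|\le2k$. There is a $(|C|+2t)$-relation consisting of the elements $\phi(p)$, $p\in C$, with signs $\epsilon(p)$, together with elements outside $Z$.*

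*Proof.* **Step 1: chaining.** Let $P,Q$ be petals, possibly equal. Starting from $\phi_0$, alternately renew the entries on $P$ and on $Q$, beginning with $P$. Call the resulting members $\phi_1,\phi_2,\dots$, and put
$$R_\ell=[\phi_0]-[\phi_1]+\dots+(-1)^\ell[\phi_\ell].$$
Each element occurs in one position and in one run of consecutive members. Its coefficient is $\pm1$ if the run has odd length, and $0$ otherwise. The coefficients add up to zero, so $R_\ell$ is a relation. The number of odd runs in a given position is as follows.

| Position lies in | $\ell=2t$ | $\ell=2t+1$ |
|---|---|---|
| both $P$ and $Q$ | $2t+1$ | $2t+2$ |
| $P$ only | $1$ | $2$ |
| $Q$ only, or neither | $1$ | $0$ |

Hence $R_{2t}$ is a $(j+t|P\cap Q|)$-relation and $R_{2t+1}$ is a $(|P|+t|P\cap Q|)$-relation. The entries of $\phi_0$ that survive in $R_{2t+1}$ are exactly those on $P$, with their original signs. Since there is no $k$-relation,
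$$k\ne j+t|P\cap Q|\quad\text{and}\quad k\ne|P|+t|P\cap Q|\qquad(0\le t\le k). \tag{2}$$
In particular $j<k$, and
$$|P\cap Q|\ne1\quad\text{for all petals }P,Q. \tag{3}$$

**Step 2: a matroid.** Call a set of positions *independent* if it contains no petal. Call a maximal independent set a *basis*.

If $I$ is independent, a member is determined by its entries outside $I$. So $n^{j-1}<n^{2j-|I|}$, which gives $|I|\le j$. This proves (b).

Let $I$ be a basis. Suppose its complement $I^c$ contains a petal $P$, and take $x\in P$. A petal inside $I+x$ then meets $P$ exactly in $x$, contrary to (3). So $I^c$ is independent. (This is Lovász's well-known two-colouring argument.) Therefore every basis has size $j$, and the complement of a basis is a basis.

Let $x\notin I$, let $C\subset I+x$ be a circuit, and let $y\in C\cap I$. Such a $y$ exists by (3). There is a circuit $C'\subset I^c+y$. Every such circuit contains $y$, so (3) forces $C\cap C'=\{x,y\}$. Hence $I^c-x+y$ contains no circuit and is a basis.

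Given bases $B,B'$ and $x\in B\setminus B'$, apply this with $I=B^c$. Since $(B')^c$ is independent, we can choose $y\in C\cap B'$. Then $y\in B'\setminus B$, and $B-x+y$ is a basis. This is the exchange axiom. So we have a matroid of rank $j$ that equals its own dual, and its circuits are the minimal petals.

Every circuit $C$ arises as above, by extending $C-x$ to a basis. So $|C|\le j+1\le k$, and some circuit $C'$ has $|C\cap C'|=2$. Step 1 with $P=C$ and $Q=C'$, choosing new entries outside $Z$, proves (d). Also (2) shows that
$$k-j\text{ is odd, and }k-|C|\text{ is odd for every circuit }C. \tag{4}$$

Two members differing in exactly one position of a circuit would violate (3). It follows that the entries on a basis determine a member. This proves (c).

**Step 3: parity.** Suppose $k$ is even. By (4), $j$ is odd and all circuits have odd size. We claim that every flat of rank $j-i$ has size congruent to $i$ modulo $2$.

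For $i=0$ this holds because $|\Omega|=2j$. For $i=1$ it holds because, by self-duality, the hyperplanes are the complements of the circuits.

Let $X$ be a flat of rank $j-i$ with $i\ge2$. Choose a flat $Y\supset X$ of rank $j-i+2$. As $W$ runs over the flats strictly between $X$ and $Y$, the sets $W\setminus X$ partition $Y\setminus X$. By induction each $|W|\equiv i-1$. If $|X|\equiv i-1$, then all the parts have even size, so $|Y|\equiv i-1$. This contradicts the induction hypothesis and proves the claim.

By (3) the matroid has no loops, so $\emptyset$ is a flat of rank $0$. The claim now says that $j$ is even, a contradiction. Thus $k$ is odd, and $j$ is even by (4). ∎

### 3.2 Proof of Theorem 1

**Removing sign conflicts.** Two signed sets of type $(a,b)$ *conflict* if they have the same sum and give some element opposite signs. This is impossible if $b=0$. For $b>0$ we bound the conflicts by a Hölder argument like Ruzsa's [17].

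Let $E$ count all solutions of (1) in $A$. Let $E'$ count those with two equal variables on the same side. By Lemmas 5 and 6(c), there are $O(n^j)$ $j$-relations for each $j\le k$. Cancelling common terms in (1) therefore gives $E\le O(n^k)+E'$.

Put $f(\chi)=\sum_{x\in A}\chi(x)$, and integrate with respect to Haar probability measure on the dual of $\Gamma$. Then $E=\int|f|^{2k}$. Since $\Gamma$ is cyclic, $\int|f(\chi^2)|^{2k}\le2E$. By Hölder's inequality,
$$E'\le k^2\int|f(\chi^2)|\,|f(\chi)|^{2k-2}=O\big(E^{1-1/(2k)}\big).$$
Hence $E=O(n^k)$ and $E'=O(n^{k-1/2})$.

Moving negative terms across turns a conflicting pair into a solution counted by $E'$, and each solution comes from boundedly many pairs. Discard the $O(n^{k-1/2})$ signed sets involved in conflicts.

**Removing repeated sums.** Write $g=g_k$. For each sum, group the remaining signed sets with that sum into disjoint lists $(S_0,\dots,S_g)$, leaving at most $g$ ungrouped. It suffices to show that there are $O(n^{k-1})$ lists in total.

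Enumerate the elements used in each list. Each has a single sign throughout that list. By the pigeonhole principle and Lemma 5, a constant proportion of the lists form a homogeneous family $\mathcal H$ of the following kind. There are fixed signs $\epsilon$ on the positions, and fixed distinct $k$-sets of positions $\Omega_0,\dots,\Omega_g$, such that $S_i$ consists of the signed entries on $\Omega_i$. The lists are disjoint, so the entries on $\Omega_0$ determine the member.

Suppose $|\mathcal H|>n^{k-1}$. For $i\ge1$ put
$$I_i=\Omega_0\setminus\Omega_i,\qquad J_i=\Omega_i\setminus\Omega_0,\qquad j_i=|I_i|=|J_i|\ge1.$$
Restrict $\mathcal H$ to $I_i\cup J_i$ and reverse the signs on $J_i$. This gives a homogeneous family $\mathcal H_i$ representing the $j_i$-relations $S_0-S_i$. Its members have at least $|\mathcal H|/n^{k-j_i}>n^{j_i-1}$ different restrictions to $I_i$.

By Lemma 6(a), $k$ is odd and every $j_i$ is even. This already gives a contradiction for even $k$.

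For odd $k$, the set $\Omega_0$ has only $g-1$ nonempty subsets of even size. So we may assume $I_1=I_2=I$, of even size $j<k$. By Lemma 6(c), $I$ contains no circuit of $\mathcal H_1$, since otherwise there would be at most $n^{j-1}$ restrictions to $I$. Choose $y\in J_1\setminus J_2$. By Lemma 6(b), $\mathcal H_1$ has a circuit $C$ with $y\in C\subset I+y$.

Fix a member $\phi$, with list $(S_0,\dots,S_g)$. Apply Lemma 6(d) to $\mathcal H_1$ and $C$, with $t=(k-j-1)/2$ and with $Z$ the support of $S_0-S_2$. The resulting relation $R$ meets $Z$ exactly in $\phi(C-y)$, and agrees there with $S_0-S_2$. So $S_0-S_2-R$ is a relation whose support has size
$$2j+(2|C|+4t)-2(|C|-1)=2k.$$
This is a contradiction.

**Sharpness.** Only odd $k$ needs proof. Let $A\subset\mathbb Z_{2N}$ be the double of a large $B_k$-set $B\subset\mathbb Z_N$. It is a weak $B_k$-set by [19, Lemma 2.1]. Its signed sums of type $(a,b)$ take at most
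$$(2+o(1))\frac{|B|^k}{a!\,b!}=(2^{1-k}+o(1))\frac{|A|^k}{a!\,b!}$$
values. So $2^{k-1}$ cannot be lowered. ∎

### 3.3 Proof of Corollary 2

Parts 1 and 2 follow by counting, using the types $(k,0)$ and $(\lceil k/2\rceil,\lfloor k/2\rfloor)$ respectively.

For part 3, put $h=\lceil k/2\rceil$. Suppose that $g_k\beta_kN/|A|^k\to M<\gamma_h$ along a sequence with $N\to\infty$. Pass to a subsequence on which the uniform measures on $A/N$ converge weakly to a measure $\nu$ on $[0,1]$. Let $X_1,X_2,\dots$ be independent with law $\nu$.

By Theorem 1, at most $g_k(N\ell+1)+o(|A|^k)$ signed sets of type $(h,k-h)$ have their sum in a given interval of length $N\ell$. So
$$X_1+\dots+X_h-X_{h+1}-\dots-X_k$$
has a density bounded by $M$. Adding further independent variables preserves this bound.

Let $u$ be the convolution of $\nu$ with the uniform density on $[0,\delta]$, and let $\tilde u(x)=u(-x)$. Then the continuous function $u^{*h}*\tilde u^{*h}$ is at most $M$. Its value at $0$ is $\|u^{*h}\|_2^2$, which is at least $\gamma_h/(1+\delta)$ by rescaling. For small $\delta$ this is a contradiction.

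Finally, let $u$ be any probability density on $[0,1]$. For $|\xi|\le\frac12$,
$$|\hat u(\xi)|\ge\int u(x)\cos\big(2\pi\xi(x-\tfrac12)\big)\,dx\ge\cos\pi\xi.$$
By Plancherel's theorem, $\gamma_h\ge\int_{-1/2}^{1/2}\cos^{2h}(\pi\xi)\,d\xi=4^{-h}\binom{2h}h$. Stirling's formula now gives the stated bounds on $F_k^*(N)$. ∎

## 4. Even cycles

Let $k\ge3$. Let $G$ be a $C_{2k}$-free graph with $n$ vertices and maximum degree at most $D$, where $D$ is large. Let $V_i(x)$ be the set of vertices at distance $i$ from $x$, and let $V_{\le i}(x)$ be the ball of radius $i$.

We use the following result of Pikhurko [16, Lemma 2.2 and Claim 3.1], also quoted in [4].

> For $1\le i\le k-1$, neither the graph induced on $V_i(x)$ nor the bipartite graph between $V_i(x)$ and $V_{i+1}(x)$ has a bipartite subgraph of minimum degree at least $k$.

It has two consequences.

- **(P1)** Every $S\subset V_{\le k-1}(x)$ spans $O(|S|)$ edges.
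- **(P2)** For $1\le i\le k$, one can *mark* $O(D^{i-1})$ edges between $V_{i-1}(x)$ and $V_i(x)$ so that every vertex of $V_i(x)$ has at most $k-1$ unmarked edges to $V_{i-1}(x)$.

For (P2), remove vertices of degree at most $k-1$ from this bipartite graph one at a time. Mark the edges that disappear when a vertex of $V_{i-1}(x)$ is removed. Fix such a marking for each root $x$.

### 4.1 Twins

Two distinct vertices are *twins* if they have at least $D^{2/3}$ common neighbours. An ordered edge $(u,y)$ is *supported* if some twin of $u$ is adjacent to $y$.

**Lemma 7.** *Every vertex has $O(D^{1/3})$ twins. Only $O(nD^{2/3})$ edges are supported in both directions.*

*Proof.* Let $T$ be the set of twins of $u$. The set $T\cup V_1(u)\subset V_{\le2}(u)$ spans at least $|T|D^{2/3}/2$ edges. By (P1) it spans $O(|T|+D)$ edges. So $|T|\le t$ for some $t=O(D^{1/3})$.

Form an auxiliary graph on the at most $nt$ ordered pairs of twins. For each edge $uy$ supported in both directions, choose a twin $u'$ of $u$ adjacent to $y$ and a twin $y'$ of $y$ adjacent to $u$. Join $(u,u')$ to $(y,y')$. Different edges $uy$ give different auxiliary edges.

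Suppose there are more than $4knt^2$ such edges. Then some auxiliary subgraph has minimum degree greater than $4kt$. Each vertex of $G$ lies in at most $2t$ ordered twin pairs. So we can greedily choose an auxiliary path $(u_0,u_0'),\dots,(u_k,u_k')$ whose pairs are disjoint.

The edges $u_iu_{i+1}'$ and $u_i'u_{i+1}$, for $1\le i\le k-2$, form two disjoint paths from $\{u_1,u_1'\}$ to $\{u_{k-1},u_{k-1}'\}$. The vertex $u_0$ is adjacent to both $u_1$ and $u_1'$. The vertex $u_k$ is adjacent to both $u_{k-1}$ and $u_{k-1}'$. This gives a $C_{2k}$, a contradiction. ∎

### 4.2 Typical paths merge through twins

A *bad $j$-pair* consists of two paths $v_0\dots v_j$ and $w_0\dots w_j$ such that $v_0=w_0$, $v_j=w_j$, the paths have no other common vertex, and $v_{j-1},w_{j-1}$ are not twins.

**Lemma 8.** *Let $2\le j\le k-1$, and assume $j\le k-2$ if $k\ge5$. For each vertex $v$ there is a set of $O(D^{j-1/3})$ paths of length $j$ from $v$ that contains a path of every bad $j$-pair starting at $v$.*

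*Proof.* Take a maximal collection of bad $j$-pairs starting at $v$ in which no path is used twice. It suffices to show that it has size $O(D^{j-1/3})$.

Regard each pair as an injective map on $2j$ positions, named $v_i$ and $w_i$. By Lemma 5, it suffices to find a $C_{2k}$ whenever a homogeneous subfamily $\mathcal H$ has more than $D^{j-1/3}$ members. Note that either of its two paths determines a member. Put
$$K=\mathrm{cl}(v_0,\dots,v_{j-1}),\qquad L=\mathrm{cl}(w_0,\dots,w_{j-1}),\qquad L'=\mathrm{cl}(w_0,\dots,w_{j-2})\subset L.$$

If $v_j\in K$, then $|\mathcal H|\le D^{j-1}$. If $w_{j-1}\in K$, then the entries at $v_0,\dots,v_{j-1}$ leave fewer than $D^{2/3}$ choices at $v_j$, so $|\mathcal H|\le D^{j-1/3}$. The same reasoning applies to $L$. If $w_{j-1}\in L'$, then $|\mathcal H|\le D^{j-2}\cdot D$. Therefore
$$v_j,w_{j-1}\notin K,\qquad v_j,v_{j-1}\notin L,\qquad v_{j-1},v_j,w_{j-1}\notin L'.$$

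Starting from $\phi_0$, make the moves $L,K,L,K,\dots$. Let $p_i,q_i,r_i$ be the entries of $\phi_i$ at $v_{j-1},v_j,w_{j-1}$. Of these three entries, an $L$-move keeps only $r_i$ and a $K$-move keeps only $p_i$. We obtain a path
$$\Pi:\quad p_0,\ q_0,\ r_0=r_1,\ q_1,\ p_1=p_2,\ q_2,\ r_2=r_3,\ \dots$$
In the cycles below, vertices from different positions are distinct by (H1).

*Case 1: $k-j=2t$.* Follow the first path of $\phi_0$ from $v$ to $p_0$. Continue along $\Pi$ to $r_{2t}$, and return to $v$ along the second path of $\phi_{2t}$. This cycle has length $2(j-1)+4t+2=2k$.

*Case 2: $k-j=2t+1$, and $w_{j-2}\notin K$ or $v_{j-2}\notin L$.* By symmetry assume $w_{j-2}\notin K$. Then $j\ge3$.

If $t\ge1$, repeat Case 1 with the first move replaced by an $L'$-move. Now $r_0\ne r_1$, and we join them through $z=\phi_0(w_{j-2})=\phi_1(w_{j-2})$. The last move is a $K$-move, so $z\ne\phi_{2t}(w_{j-2})$. We get a cycle of length $2j+4t+2=2k$.

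If $t=0$, the hypothesis forces $j=3$ and $k=4$. Then $K=\{v_0,v_1,v_2\}$. The paths $v_2v_3w_2w_1w_0$ of two members related by a $K$-move form a $C_8$.

*Case 3: $k-j$ is odd, $w_{j-2}\in K$ and $v_{j-2}\in L$.* The entries $y$ at $v_{j-2}$ and $z$ at $w_{j-2}$ never change. So $y$ is adjacent to every $p_i$, and $z$ is adjacent to every $r_i$.

If $k$ is odd, join $y$ to both ends of the initial segment of $\Pi$ of length $2k-2$. This gives a $C_{2k}$.

If $k$ is even, then $j\ge3$, so $y\ne z$. Take two disjoint segments of $\Pi$ of lengths $2$ and $2k-6$, each with one $p$-end and one $r$-end. This is possible because both lengths are $2$ modulo $4$. Joining the $p$-ends to $y$ and the $r$-ends to $z$ gives a $C_{2k}$. ∎

Fix these sets of paths for all $v$ and all admissible $j$, and call their members *exceptional*. A walk $x_0x_1\dots x_k$ is *good* if the following hold for each $1\le i\le k$.

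- **(G1)** $x_i\in V_i(x_0)$, and the edge $x_{i-1}x_i$ is unmarked for the root $x_0$.
- **(G2)** $x_i$ has no twin in $V_{\le i-1}(x_0)$.
- **(G3)** No segment $x_h\dots x_i$ is exceptional.

For $y\in V_i(x)$, let $b(x,y)$ be the number of vertices that immediately precede $y$ on some good walk from $x$. By (P2), $b(x,y)\le k-1$.

**Lemma 9.** *Only $O(nD^{k-1/3})$ walks of length $k$ are not good. If $x_0\dots x_k$ is good and $b(x_0,x_i)\ge2$, then $i\ge2$ and at least one of the following holds:*

1. *$(x_{i-1},x_i)$ is supported;*
2. *$k\ge5$, $i\ge k-1$, and $(x_i,x_{i-1})$ is not supported.*

*Proof.* Fix $x_0$. By (P2), any vertex is reached by $O(1)$ initial segments satisfying (G1).

If (G1) first fails at $i$, then $x_{i-1}x_i$ is marked or lies inside $V_{\le i-1}(x_0)$. By (P1) and (P2) there are $O(D^{i-1})$ such edges, giving $O(D^{k-1})$ walks.

If (G1) always holds but (G2) fails at $i$, then Lemma 7 leaves $O(D^{i-2/3})$ choices for $x_i$, giving $O(D^{k-2/3})$ walks. By Lemma 8, (G3) fails for $O(D^{k-1/3})$ walks. This proves the first assertion.

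Now let $x_0'\dots x_k'$ be another good walk with $x_0'=x_0$, $x_i'=x_i$ and $x_{i-1}'\ne x_{i-1}$. Let $h<i$ be the largest index with $x_h=x_h'$, and put $j=i-h\ge2$. By (G1), the two segments from $h$ to $i$ form a cycle of length $2j$. So $j\le k-1$.

Suppose $(x_{i-1},x_i)$ is not supported. Then the two segments form a bad $j$-pair. By (G3) and Lemma 8, we must have $k\ge5$ and $j=k-1$.

If a twin $y$ of $x_i$ were adjacent to $x_{i-1}$, then $y$ would lie off this cycle by (G2). Choose a common neighbour $z$ of $y$ and $x_i$ off the cycle. Replacing the edge $x_{i-1}x_i$ by the path $x_{i-1}yzx_i$ would give a $C_{2k}$. So the second alternative holds. ∎

### 4.3 Counting endpoints

Let $G$ have $e$ edges, and define $\Lambda$ by
$$\log\Lambda=\frac1{2e}\sum_vd(v)\log d(v).$$
By convexity, $\Lambda\ge2e/n$.

**Proposition 10.** *Fix $c>0$ and suppose $e\ge cnD$. As $D\to\infty$, the number $Q$ of ordered pairs of vertices at distance $k$ satisfies*
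$$Q\ge(1-o(1))\,\frac{2e\,\Lambda^{k-1}}{(k-1)^{(k-1)/2}}.$$

*Proof.* Let $X_0\dots X_k$ be the stationary simple random walk on $G$. Each $(X_{i-1},X_i)$ is a uniformly random ordered edge. A given walk $x_0\dots x_k$ has probability
$$\Big(2e\prod_{i=1}^{k-1}d(x_i)\Big)^{-1}.$$

Put $\delta=D^{-1/(3k)}$. The walk visits a vertex of degree less than $\delta D$ with probability $O_c(\delta)$. By Lemma 9, the remaining walks that are not good have total probability $O_c(D^{-1/3}\delta^{1-k})=O_c(\delta)$. So the walk is good with probability $\rho=1-o(1)$. Write $\mathbb E^*$ for expectation conditioned on this event.

Let $\alpha$ be the proportion of ordered edges that are supported. By Lemma 7, a proportion $o(1)$ of the edges are supported in both directions. Hence $\alpha\le\frac12+o(1)$.

On a good walk, let $Y$ count the indices $i$ with $b(X_0,X_i)\ge2$. If $k\le4$, Lemma 9 gives $\mathbb E^*Y\le(k-1)\alpha+o(1)$.

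Suppose $k\ge5$. Each index $2\le i\le k-2$ contributes at most $\alpha+o(1)$ to $\mathbb E^*Y$. An index $i\in\{k-1,k\}$ is counted only if $(X_i,X_{i-1})$ is not supported or the edge is supported in both directions. So it contributes at most $1-\alpha+o(1)$. The total is at most $2+(k-5)\alpha+o(1)$. Thus, for every $k\ge3$,
$$\mathbb E^*Y\le\frac{k-1}2+o(1). \tag{5}$$

Give a good walk the weight $\prod_{i=1}^kb(x_0,x_i)^{-1}$, which is at least $(k-1)^{-Y}$. This weight is the probability of tracing the walk backwards from $x_k$, choosing at each vertex $y$ uniformly among the $b(x_0,y)$ possible predecessors. So the good walks with given endpoints have total weight at most $1$. Therefore
$$Q\ge2e\,\rho\;\mathbb E^*\Big[(k-1)^{-Y}\prod_{i=1}^{k-1}d(X_i)\Big]. \tag{6}$$

Since $\log(d(X_i)/D)\le0$ and $2c\le\Lambda/D\le1$, we have
$$\mathbb E^*\log\frac{d(X_i)}D\ge\frac1\rho\log\frac\Lambda D=\log\frac\Lambda D-o(1). \tag{7}$$
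Apply Jensen's inequality $\mathbb E^*W\ge\exp(\mathbb E^*\log W)$ in (6), and use (5) and (7). ∎

### 4.4 Proofs of Theorem 3 and Corollary 4

*Proof of Theorem 3.* Let $N$ be the total number of vertices. Suppose that, for some $\eta>0$ and arbitrarily large $N$, a $C_{2k}$-free graph exceeds the stated main term by $\eta N^{1+1/k}$.

Let $\lambda$ be a large fixed integer and put $D=\lambda N^{1/k}$. By the Bondy–Simonovits theorem, the set $S$ of vertices of degree greater than $D$ has size $O(N/\lambda)$. Split the other vertices into $\lambda$ nearly equal parts, and apply that theorem to the union of $S$ with each part. This shows that $O(\lambda^{-1/k}N^{1+1/k})$ edges meet $S$.

Delete these edges. For large $\lambda$, the number $e$ of remaining edges still exceeds the main term by $\frac12\eta N^{1+1/k}$. In particular Proposition 10 applies, with $c=\eta/(2\lambda)$.

In the general case $Q\le n^2$ and $\Lambda\ge2e/n$. Hence
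$$(2e)^k\le(1+o(1))(k-1)^{(k-1)/2}n^{k+1}.$$

In the bipartite case with $k$ odd, $Q\le2mn$. Convexity on each side gives $\Lambda\ge e/\sqrt{mn}$. Hence
$$e^k\le(1+o(1))(k-1)^{(k-1)/2}(mn)^{(k+1)/2}.$$
Each inequality contradicts the corresponding assumption. ∎

*Proof of Corollary 4.* The upper bound follows from Theorem 3, since $4^{2/5}(4n^2)^{3/5}=4n^{6/5}$.

The lower bound is the construction of Lazebnik, Ustimenko and Woldar [14]. Take a bipartite graph $H$ of girth greater than $2k$, and replace each vertex on one side by $k-1$ copies.

A $2k$-cycle in the new graph would project to a closed walk in $H$ whose image is a tree. Each uncopied vertex of the walk is visited once, so the walk enters and leaves it by the same edge. The other $k$ vertices of the cycle would then all be copies of one vertex, which is impossible. So the new graph is $C_{2k}$-free.

For $k=5$, let $H$ be the incidence graph of a generalized hexagon of prime order $q$ [2]. It is $(q+1)$-regular, has girth $12$, and has $1+q+\dots+q^5$ vertices on each side. Choose the largest prime $q$ for which this number is at most $n$. Then $q^5\sim n$, and the new graph has $(4+o(1))n^{6/5}$ edges. ∎

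Finally, let $k$ be odd, and let $H$ have girth greater than $2k$ and parts of comparable sizes $m$ and $n$. Applying Theorem 3 to the same blow-up gives $e(H)\le(1+o(1))(mn)^{(k+1)/(2k)}$. This is exactly the leading term of the bipartite Moore bound [12]. Any smaller bipartite constant in Theorem 3 would therefore improve that bound.
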